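\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\Q}{{\mathbb Q}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Lstp}{Lstp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\bdd}{bdd}
\DeclareMathOperator{\cb}{cb}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Deriving 1-basedness from $n$-dependence]
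{Deriving 1-basedness from $n$-dependence in simple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In an $n$-dependent simple theory, every type of SU-rank 1 is stable or
1-based. Hence every $\omega$-categorical supersimple $n$-dependent theory
is 1-based.
\end{abstract}

\maketitle

Geometric stability theory began with Zilber's theorem that an
$\omega$-categorical strongly minimal set is locally modular \cite{Z}.
Cherlin, Harrington and Lachlan \cite{CHL} built on it to show that an
$\omega$-categorical superstable theory has finite rank and is 1-based. The
structure theory of totally categorical theories rests on these two results.

In simple theories the consequences of 1-basedness are much better understood
than its causes. De Piro and Kim \cite{DK} recover a vector space in any
non-trivial 1-based $\omega$-categorical simple theory. De Piro, Kim and
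Millar \cite{DKM}, through their group configuration theorem, replace
$\omega$-categoricity there by 4-amalgamation. But Zilber's theorem itself
fails. Hrushovski \cite{Hr} constructed $\omega$-categorical theories of
SU-rank 1 which are not 1-based, and such constructions can even have
independent $n$-amalgamation for all $n$ \cite{Mar}. Two substantial unstable
classes are known to be 1-based: the smoothly approximable structures
\cite{CHr}, and the simple structures homogeneous in a finite relational
language. The latter result is due to Baldwin, Freitag and Mutchnik
\cite{BFM}, after Koponen's work on the binary case \cite{Ko}.

On the other hand, Shelah's $n$-dependence \cite{S} grades theories by the
arity of the random hypergraphs they encode. The 1-dependent simple theories
are exactly the stable ones. For larger $n$ one also finds random hypergraphs
and vector spaces over finite fields with forms. Pseudofinite fields, and more
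generally PAC fields which are not separably closed, are $n$-dependent for no
$n$ \cite{B}, \cite{He}, and Chernikov and Hempel conjectured that
$n$-dependent fields are dependent \cite{CHe}. We show that in rank 1 such a
collapse is caused by the geometry alone, with no field in sight: {\em in a
simple theory which is $n$-dependent for some $n$, every type of SU-rank 1 is
stable or 1-based} (Theorem \ref{main}). From this we extend the theorems of
Zilber and Cherlin--Harrington--Lachlan from $n=1$ to all $n$: {\em every
$\omega$-categorical supersimple $n$-dependent theory is 1-based} (Theorem
\ref{zilber}). This covers all supersimple structures interpretable in a
finitely homogeneous one, whether or not the latter is simple. It also answers,
for $n$-dependent structures, the question of Elwes and Macpherson \cite{EM}
whether $\omega$-categorical measurable structures are 1-based. We do not
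settle that question in general.

Neither theorem uses any amalgamation beyond the independence theorem. Higher
amalgamation enters only in section 5, where we apply \cite{DKM} to the types
which are neither stable nor trivial. The proof takes a random hypergraph of
the largest arity that the type can define, and shows that the elements which
cannot detect it are closed under algebraic closure. The use of
hypergraph-indexed indiscernibles, and the device of changing one edge at a
time, come from Chernikov, Palac\'{\i}n and Takeuchi \cite{CPT}.

For background on simplicity we refer to \cite{W}. Throughout, $T$ is a
complete simple theory and $\CM=\CM^{eq}$ is a large saturated model. Elements
are imaginaries, tuples are finite, and sets and models are small.
Hyperimaginaries occur only as canonical bases and as the group elements of
section 5. {\em Strong type} means Lascar strong type, $a\equiv^L_Ab$ denotes
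equality of strong types over $A$, and $\cb(a/B)$ is the canonical base of
$\Lstp(a/B)$. We identify $m$ with $\{0,\dots,m-1\}$.

\section{Around $n$-dependence}

\begin{Definition}
Let $\varphi(x;y_1,\dots,y_k)$ be a formula. An {\em $m$-box} is a family of
tuples $(b^j_i\mid 1\leq j\leq k,\ i<m)$ with $b^j_i$ of the sort of $y_j$. A
tuple $a$ {\em cuts out} $\pi\subseteq m^k$ if
$$\models\varphi(a;b^1_{i_1},\dots,b^k_{i_k})\quad\text{iff}\quad
(i_1,\dots,i_k)\in\pi .$$
The formula has $\mathrm{IP}_k$ if for every $m$ there is an $m$-box on which
every subset of $m^k$ is cut out. We say $T$ is {\em $n$-dependent} if no
formula has $\mathrm{IP}_n$.
\end{Definition}

Clearly $n$-dependence implies $(n+1)$-dependence, and it is preserved under
interpretations and under naming parameters.

\begin{Example}
The random graph and an infinite symplectic space over a finite field are
2-dependent, of SU-rank 1, unstable and 1-based. An algebraically closed field
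is stable and not 1-based. If we add a generic predicate $P$ to the field, the
rank is still 1, and the theory is now neither stable nor 1-based. But then
$P(x+y_1+\dots+y_k)$ has $\mathrm{IP}_k$, for every $k$.
\end{Example}

We use the following standard results \cite{KP}, \cite{K}, \cite{HKP},
\cite{W}.

\begin{Fact}\label{basic}
\begin{enumerate}
\item The relation $u\equiv^L_wu'$ is defined by a partial type
$\Theta(u,u',w)$ over $\emptyset$. Moreover $a\equiv^L_Ab$ iff
$a\equiv^L_{A_0}b$ for all finite $A_0\subseteq A$.
\item {\rm (The independence theorem)} Let $B_0,\dots,B_{m-1}$ be
$A$-independent. Suppose $c_0,\dots,c_{m-1}$ have the same strong type over
$A$, and $c_i\ind_AB_i$. Then there is $c\ind_AB_0\dots B_{m-1}$ with
$c\equiv^L_{AB_i}c_i$ for all $i$.
\item If $J$ is an infinite Morley sequence in $\Lstp(a/B)$, then
$\cb(a/B)\in\bdd(J)$.
\end{enumerate}
\end{Fact}

Recall that $p\in S(A)$ is {\em stable} if no formula $\varphi(x,y)$ has the
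order property with $x$ ranging over the realizations of $p$. It is {\em
1-based} if $\cb(a/B)\in\bdd(Aa)$ for every tuple $a$ of realizations of $p$
and every $B\supseteq A$. The theory is 1-based if all its types are.

For the rest of this section, $p\in S(A)$ has SU-rank 1 and $D$ is its set of
realizations.

\begin{Definition}
\begin{itemize}
\item A tuple $(z_1,\dots,z_l)$ from $D$ is {\em generic over $B$} if
$z_i\notin\acl(ABz_1\dots z_{i-1})$ for all $i$.
\item A formula has {\em generic $\mathrm{IP}_k$} on $D$ if for every $m$
there is an $m$-box on which every subset of $m^k$ is cut out by a tuple from
$D$ generic over the box.
\item The {\em level} of $p$ is the supremum of those $k\geq1$ for which some
formula has generic $\mathrm{IP}_k$ on $D$. It is $0$ if there are none.
\end{itemize}
\end{Definition}

Being generic over $B$ is a type-definable condition on the tuple and $B$
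together. If $T$ is $n$-dependent, the level of $p$ is less than $n$.

\begin{Lemma}\label{stable}
\begin{enumerate}
\item $p$ is stable iff for every model $M\supseteq A$ and all
$c,c'\in D\setminus M$, $c\equiv^L_Ac'$ implies $c\equiv_Mc'$.
\item If $p$ is unstable, then its level is at least 1, and all its
non-algebraic extensions are unstable.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose the condition in (1) holds. Then over a model $M\supseteq A$, $p$ has
at most $|M|$ algebraic extensions and a bounded number of non-algebraic ones.
By the usual counting of types, $p$ is stable.

Suppose it fails for $M,c,c'$, say
$\models\varphi(c,b)\wedge\neg\varphi(c',b)$ with $b\in M$. Take
$A$-independent realizations $b_0,\dots,b_{m-1}$ of $\Lstp(b/A)$. Both
$\varphi(x,b_i)$ and $\neg\varphi(x,b_i)$ belong to nonforking extensions of
$\Lstp(c/A)$. So by the independence theorem, $\varphi$ has generic
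$\mathrm{IP}_1$. In particular $p$ is unstable.

Still with these $M,c,c'$, let $B\supseteq A$ and $d\in D\setminus\acl(B)$.
Conjugating $Mcc'$ over $A$, we can assume $c\equiv^L_Ad$ and $M\ind_AB$. The
independence theorem gives $d_0,d_1\models\Lstp(d/B)$ outside $\acl(MB)$ with
$d_0\equiv_Mc$ and $d_1\equiv_Mc'$. Hence the condition in (1) fails for
$\tp(d/B)$.
\end{proof}

We shall use the failure of 1-basedness in the following form.

\begin{Lemma}\label{config}
Suppose $p$ is not 1-based. Then there are $B\supseteq A$, a tuple $w$ from
$D$, a subtuple $a$ of $w$, and $z\in D\setminus\acl(Aw)$ such that
$z\in\acl(AwJ)$ for every infinite Morley sequence $J$ in $\Lstp(a/B)$.
\end{Lemma}

\begin{proof}
Choose $a$ and $B$ with $e=\cb(a/B)\notin\bdd(Aa)$. Let $d_0,d_1,\dots\in D$
list the coordinates of an infinite Morley sequence in $\Lstp(a/B)$. By
\ref{basic}.3, $e$ is bounded over this sequence, so the sequence forks with
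$e$ over $Aa$. Hence some $z=d_j$ forks with $e$ over $Aw$, where
$w=ad_0\dots d_{j-1}$. As $\SU(p)=1$, this says $z\notin\acl(Aw)$ and
$z\in\bdd(Awe)$. Now apply \ref{basic}.3 to $J$.
\end{proof}

\section{Strong types over an indiscernible array}

In sections 2 and 3, $T$ is $n$-dependent and $p$ is an {\em unstable} type of
SU-rank 1. We name its parameters, so $A=\emptyset$. Let $k$ be the level of
$p$. Then $1\leq k<n$. Fix a formula $\varphi(x;y_1,\dots,y_k)$ having generic
$\mathrm{IP}_k$ on $D$.

Let $I$ be the disjoint union of $k$ copies $I_1,\dots,I_k$ of $(\Q,<)$, and
let $H=\Aut(\Q,<)^k$ act on it, with the topology of pointwise convergence.
For $S\subseteq I$ put
$$\Box S=(S\cap I_1)\times\dots\times(S\cap I_k).$$
Choose $R\subseteq\Box I$ so that $(I,R)$ is the Fra\"{\i}ss\'e limit of the
finite ordered $k$-partite $k$-uniform hypergraphs. (For $k=1$, $R$ is a dense
and codense subset of $\Q$.) Let $H_R\leq H$ be the stabilizer of $R$.

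\begin{Fact}\label{ea}
Every continuous action of $H$ or of $H_R$ on a non-empty compact Hausdorff
space has a fixed point.
\end{Fact}

By \cite{KPT} this is equivalent to the Ramsey property of the two classes of
finite structures concerned. For $H$ that is the product Ramsey theorem. For
$H_R$ it is the theorem of Ne\v{s}et\v{r}il--R\"odl \cite{NR} and
Abramson--Harrington \cite{AH}, whose partite form is in the appendix of
\cite{CPT}.

\medskip

We now build an array on which $H$ acts. Consider the following condition on a
family $Y=(b_s\mid s\in I)$, where $b_s$ has the sort of $y_j$ for $s\in I_j$,
and $Y_S=(b_s\mid s\in S)$.
\begin{quote}
$(\sharp)$\ \ For each finite $S\subseteq I$, every subset of $\Box S$ is cut
out, via $\varphi$, by a tuple from $D$ generic over $Y_S$.
\end{quote}
This condition is type-definable. It is consistent by the choice of $\varphi$,
and it passes from a box to its sub-boxes. Let $T^*$ be a Skolemization of
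$T$. By Ramsey's theorem and compactness, some model of $T^*$ contains a family
$Y$ satisfying $(\sharp)$ whose $k$ sequences are mutually indiscernible in the
sense of $T^*$.

Let $N$ be the Skolem hull of $Y$, and $N_S$ that of $Y_S$. From now on we
forget the Skolem functions and regard these as elementary submodels of $\CM$.
The group $H$ acts on $N$ by automorphisms, with $h(b_s)=b_{h(s)}$, and
\begin{quote}
$(\dag)$\ \ if $h$ fixes $S$ pointwise, then it fixes the model
$N_S\supseteq Y_S$ pointwise.
\end{quote}
In particular $H$ acts continuously on each type space $S_x(N)$.

The group $H$ also acts on strong types over $Y$. Namely,
$h\cdot\Lstp(a/Y)=\Lstp(\sigma(a)/Y)$ for any $\sigma\in\Aut(\CM)$ extending
the action of $h$ on $N$. This does not depend on $\sigma$, since $N$ is a
model containing $Y$. The map $\tp(a/N)\mapsto\Lstp(a/Y)$ commutes with $H$,
and by \ref{basic}.1 its fibers are closed.

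\begin{Definition}
A tuple $a$ is {\em $R$-invariant} if $\Lstp(a/Y)$ is fixed by $H_R$. It is
{\em blind} if $\Lstp(a/Y)$ is fixed by $H$.
\end{Definition}

Both properties pass to subtuples. An $R$-invariant tuple can detect nothing on
$I$ beyond the orderings and $R$, and a blind tuple does not detect $R$ either.

\begin{Lemma}\label{fix}
\begin{enumerate}
\item A non-empty closed subset of $S_x(N)$ which is preserved by $H$ (by
$H_R$, resp.) contains the type of a blind (an $R$-invariant, resp.) tuple.
\item For every tuple $w$ there is a blind $w'\equiv^Lw$ with $w'\ind Y$.
\item If $a$ is blind and $c\in\acl(a)$, then $ac$ is blind.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Immediate from \ref{ea}.

(2) The set $\{\tp(w'/N)\mid w'\equiv^Lw,\ w'\ind Y\}$ is non-empty and closed.
It is preserved by $H$, because $H$ fixes the model $N_\emptyset$ pointwise.
Apply (1).

(3) Every $H$-conjugate of $\Lstp(ac/Y)$ restricts to $\Lstp(a/Y)$. So it has a
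realization $ac'$, and then $ac'\equiv ac$. There are only finitely many such
$c'$, so the orbit of $\Lstp(ac/Y)$ is finite. Its preimage in the type space
over $N$ is therefore closed. By (1) the orbit contains a fixed point, so it is
a single point.
\end{proof}

The next example shows why we need strong types, and hence the model $N$. With
ordinary types over $Y$, Theorem \ref{key} below would be false.

\begin{Example}
Take sorts $D$, $E$ and a two-to-one cover of $E$, and let each element of $D$
choose, generically, one point from each fiber. This theory is interpretable in
the random bipartite graph, and the type of $D$ has level 1. If $Y$ is a
sequence of distinct elements of $E$, then $Y$ is indiscernible over each
$z\in D$. Yet the set on which two elements $z,z'$ make the same choice is an
arbitrary subset of $Y$.
\end{Example}

\section{Algebraic closedness of the blind elements}

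The following theorem is the only place where the maximality of $k$ is used.

\begin{Theorem}\label{key}
Let $a$ be a tuple and $z\in D\setminus\acl(Ya)$. If $a$ and $z$ are both blind
and $az$ is $R$-invariant, then $az$ is blind.
\end{Theorem}

\begin{proof}
Let $r=\Lstp(az/Y)$, and suppose $r$ is not fixed by $H$. We shall find a
formula having generic $\mathrm{IP}_{k+1}$.

\medskip

\noindent{\bf Claim 1.} For finite $S\subseteq I$ and $h\in H$, the restriction
of $h^{-1}r$ to $Y_S$ depends only on the set $E=h^{-1}(R)\cap\Box S$.

\smallskip

Suppose $h'$ gives the same set. By homogeneity of $(I,R)$ there is $g\in H_R$
such that $gh$ and $h'$ agree on $S$. Thus $h'=ght$ where $t$ fixes $S$
pointwise, and $h'^{-1}r=t^{-1}h^{-1}r$. By $(\dag)$, $t^{-1}$ does not change
strong types over $Y_S$. This proves the claim.

\medskip

Denote this strong type over $Y_S$ by $\rho_E$. By universality of $(I,R)$ it
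is defined for every $E\subseteq\Box S$. As $r$ is not fixed by $H$,
\ref{basic}.1 gives a finite $S$ for which the $\rho_E$ are not all equal.
Changing one edge at a time, we find $E\subseteq\Box S$ and
$\bar s=(s_1,\dots,s_k)\in\Box S\setminus E$ such that
$$\rho_E\neq\rho_{E'},\quad\text{where }E'=E\cup\{\bar s\}.$$
The solution sets of $\rho_E$ and $\rho_{E'}$ are type-definable. So by
compactness there is a formula $\theta(u,u',w)$, implied by $\Theta(u,u',w)$,
such that
\begin{center}
$\models\neg\theta(c,c',Y_S)$ whenever $c\models\rho_{E'}$ and
$c'\models\rho_E$.\ \ $(*)$
\end{center}

Now fix $m$. Obtain $S^+\subseteq I$ from $S$ by replacing each $s_j$ with $m$
points $s_{j,0},\dots,s_{j,m-1}\in I_j$, all in the same cut as $s_j$ over
$S\setminus\{s_j\}$. For $\bar\imath\in m^k$, choose $t_{\bar\imath}\in H$
which sends each $s_j$ to $s_{j,i_j}$ and fixes the rest of $S$. Put
$Y_{\bar\imath}=t_{\bar\imath}(Y_S)$.

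\medskip

\noindent{\bf Claim 2.} There are $H$-conjugates $r_\pi$ of $r$
$(\pi\subseteq m^k)$ such that, whenever $c\models r_\pi$ and
$c'\models r_\emptyset$,
$$\models\neg\theta(c,c',Y_{\bar\imath})\quad\text{iff}\quad\bar\imath\in\pi.$$

Let $f:S^+\to S$ send each $s_{j,i}$ to $s_j$ and fix the other points. Put
$$E_\pi=f^{-1}(E)\cup\{t_{\bar\imath}(\bar s)\mid\bar\imath\in\pi\}
\subseteq\Box S^+ .$$
Choose $h_\pi\in H$ with $h_\pi^{-1}(R)\cap\Box S^+=E_\pi$, and let
$r_\pi=h_\pi^{-1}r$. The set $(h_\pi t_{\bar\imath})^{-1}(R)\cap\Box S$ is $E'$
if $\bar\imath\in\pi$, and $E$ otherwise. So by Claim 1, the restriction of
$r_\pi$ to $Y_{\bar\imath}$ is $t_{\bar\imath}(\rho_{E'})$ in the first case
and $t_{\bar\imath}(\rho_E)$ in the second. The restriction of $r_\emptyset$ is
always $t_{\bar\imath}(\rho_E)$. If $\bar\imath\in\pi$, then
$\neg\theta(c,c',Y_{\bar\imath})$ follows from $(*)$. If not, then
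$c\equiv^L_{Y_{\bar\imath}}c'$, so $\theta(c,c',Y_{\bar\imath})$ holds. Claim 2
is proved.

\medskip

Since $a$ and $z$ are blind, {\em every} $r_\pi$ restricts to $\Lstp(a/Y)$ and
to $\Lstp(z/Y)$. This lets us amalgamate them. Take $Y$-independent
realizations $a_0,\dots,a_{m-1}$ of $\Lstp(a/Y)$. Let $\Pi\subseteq m^{k+1}$,
and put $\pi_j=\{\bar\imath\mid(\bar\imath,j)\in\Pi\}$. For each $j<m$ there is
$z_j$ with $a_jz_j\models r_{\pi_j}$. Then $z_j\equiv^L_Yz$ and
$z_j\ind_Ya_j$. By the independence theorem over $Y$, there is
$z'\ind_Ya_0\dots a_{m-1}$ such that
$$a_jz'\models r_{\pi_j}\quad\text{for all }j<m.$$
In the same way there is $z''\ind_Ya_0\dots a_{m-1}$ with
$a_jz''\models r_\emptyset$ for all $j$. By extension we can take $z''$
independent from $z'$ over $Ya_0\dots a_{m-1}$. Then the pair $(z',z'')$ is
generic over $Ya_0\dots a_{m-1}$, and by Claim 2,
$$\models\neg\theta(a_jz',a_jz'',Y_{\bar\imath})\quad\text{iff}\quad
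(\bar\imath,j)\in\Pi .$$

The tuple $Y_{\bar\imath}$ consists of $b_{s_{1,i_1}},\dots,b_{s_{k,i_k}}$ and
a part $d$ which does not depend on $\bar\imath$. So the $k$ sequences
$(b_{s_{j,i}}\mid i<m)$ together with $(a_id\mid i<m)$ form an $m$-box, on
which $(z',z'')$ cuts out $\Pi$. Neither the box nor the formula depends on
$\Pi$, and the formula does not depend on $m$. Hence the level of $p$ is at
least $k+1$, a contradiction.
\end{proof}

By induction on length, we obtain:
\begin{quote}
$(\ddag)$\ \ If a tuple from $D$ is generic over $Y$ and $R$-invariant, and
each of its coordinates is blind, then the tuple is blind.
\end{quote}

\begin{Lemma}\label{closed}
\begin{enumerate}
\item Some $z\in D\setminus\acl(Y)$ is $R$-invariant and not blind.
\item Let $c=(c_1,\dots,c_l)$ be a tuple from $D$ such that $c\ind Y$ and each
$c_i$ is blind. Then every $R$-invariant $z\in\acl(c)$ is blind.
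\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Consider the types over $N$ of tuples $c$ from $D$, generic over $Y$, such
that for all $\bar s\in\Box I$,
$$\models\varphi(c;b_{s_1},\dots,b_{s_k})\quad\text{iff}\quad\bar s\in R.$$
By $(\sharp)$ and compactness they form a non-empty closed set, and $H_R$
preserves it. By \ref{fix}.1 some such $c$ is $R$-invariant. It is not blind,
since $H$ does not preserve $R$. By $(\ddag)$ one of its coordinates is not
blind.

(2) Passing to a maximal independent subtuple, we can assume that $c$ is
generic over $Y$. Consider the types over $N$ of tuples $c'z'$ such that
\begin{center}
$c'z'\equiv cz$,\quad $c'$ is generic over $Y$,\quad $z'\equiv^L_Yz$,\quad and
$c'_i\equiv^L_Yc_i$ for each $i$.
\end{center}
They form a non-empty closed set. It is preserved by $H_R$, since $z$ and each
$c_i$ are $R$-invariant. So some such $c'z'$ is $R$-invariant. Then $c'$ is
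blind by $(\ddag)$, and $c'z'$ is blind by \ref{fix}.3. As $z\equiv^L_Yz'$, $z$
is blind too.
\end{proof}

\section{The dichotomy for types of SU-rank 1}

A canonical base is recovered from a Morley sequence, and every term of a
Morley sequence of a blind tuple is blind. We play this against \ref{closed}.

\begin{Theorem}\label{main}
Let $T$ be simple and $n$-dependent for some $n$. Then every type of SU-rank 1
is stable or 1-based.
\end{Theorem}

\begin{proof}
Suppose $p$ is neither. Name its parameters, and take $Y$ as in section 2. Let
$B,w,a,z$ be given by \ref{config}. The conclusion of \ref{config} is preserved
by automorphisms, so we are free to move $Bwz$ while keeping $Y$ fixed. We do
so in three steps.

First, by \ref{closed}.1, we can assume that $z\ind Y$ and that $z$ is
$R$-invariant and not blind. Secondly, by \ref{fix}.2, there is a blind
$w'\equiv^Lw$ with $w'\ind Y$. Since $w\ind z$ and $z\ind Y$, the independence
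theorem gives
$$w''\models\Lstp(w/z)\cup\Lstp(w'/Y),\qquad w''\ind zY.$$
Moving $Bw$ over $z$, we can assume $w=w''$. So $w$ is blind and $wz\ind Y$.
Thirdly, moving $B$ over $wz$, we can assume
\begin{center}
$Bwz\ind Y$.\ \ $(*)$
\end{center}

Now let $J$ be an infinite Morley sequence in $\Lstp(a/BY)$ with
$J\ind_{BY}wz$. By $(*)$, $a\ind_BY$. Hence $J$ is also a Morley sequence in
$\Lstp(a/B)$, and $J\ind_BY$. It follows that $J\ind_BYwz$, and with $(*)$ that
$Jw\ind Y$.

Each term of $J$ has the same strong type over $Y$ as $a$, which is a subtuple
of the blind tuple $w$. So every coordinate of $Jw$ is blind. By \ref{config},
$z$ is algebraic over finitely many of these coordinates. Then \ref{closed}.2
says that $z$ is blind, a contradiction.
\end{proof}

\section{The hyperdefinable group of an unstable type}

We next examine the unstable types which \ref{main} allows. In a symplectic
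space over a finite field, new parameters keep defining new subgroups of finite
index. We show that something of the kind must always happen. For a group $G$
hyperdefinable over $A$, let $G^0_A$ be its smallest $A$-hyperdefinable
subgroup of bounded index. We need the stabilizer theorem
\cite[section 4.5]{W}.

\begin{Fact}\label{stab}
Let $G$ be hyperdefinable over a model $N$, let $q$ be a generic type of
$G^0_N$ over $N$, and let $u\in G^0_N$ be generic over $N$. Then there is
$a\models q$ with $a\ind_Nu$ and $u\cdot a\models q$.
\end{Fact}

\begin{Proposition}\label{group}
Let $T$ be $n$-dependent, and let $G$ be a group hyperdefinable over a model
$M$. Suppose a generic $g\in G$ is interbounded over $M$ with an element $z$
such that $\tp(z/M)$ is unstable of SU-rank 1. Then $G$ has no smallest
hyperdefinable subgroup of bounded index.
\end{Proposition}

\begin{proof}
Suppose $G^0$ is such a subgroup. By \ref{stable}.2 we may enlarge $M$
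independently from $z$. So we can assume $G^0=G^0_B$ for all $B\supseteq M$.
Enlarge $M$ once more to contain a representative of an independent
realization $g_0$ of $\tp(g/M)$, and replace $g$ by $g_0^{-1}g$. Thus we can
also assume $g\in G^0$. Name $M$, and apply section 2 to $p=\tp(z)$.

By \ref{closed}.1 we can assume that $z\ind Y$ and that $z$ is $R$-invariant
and not blind. By \ref{fix}.2 there is $g_*z_*\equiv gz$ with $z_*$ blind and
$z_*\ind Y$. By extension we can take both $z$ and $z_*$ independent from $N$.
Then $g$ and $g_*$ are generic over $N$ in $G^0=G^0_N$. Let $q=\tp(g_*/N)$.

\medskip

\noindent{\bf Claim.} There are $N$-independent $g_1,g_2\models q$ with
$g_1g_2=g$.

\smallskip

This is due to Pillay, Scanlon and Wagner \cite{PSW}, and we recall the
argument. Take $a,b\models q$ with $\{a,b,g\}$ independent over $N$. Put
$d=a\cdot b$ and $u=g\cdot d^{-1}$. Then $u$ is generic in $G^0_N$, $u\ind_Nd$
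and $a\ind_Nd$. By \ref{stab} there is $u_1\equiv_Nu$ with $u_1\ind_Na$ and
$u_1a\models q$. The independence theorem gives
$u'\models\tp(u_1/Na)\cup\tp(u/Nd)$, independent from $\{a,d\}$ over $N$. Then
$u'a$ and $b$ are $N$-independent realizations of $q$, and their product $u'd$
realizes $\tp(g/N)$. An automorphism over $N$ finishes the claim.

\medskip

Choose $z_i$ with $g_iz_i\equiv_Ng_*z_*$. Then $z_1$ and $z_2$ are blind,
$z_1z_2\ind Y$, and $z\in\acl(z_1z_2)$. This contradicts \ref{closed}.2.
\end{proof}

A type $p\in S(A)$ of SU-rank 1 is {\em trivial} if, over every $B\supseteq A$,
pairwise independent realizations of $p$ are independent. The group
configuration theorem of \cite{DKM} supplies a group in the remaining case. Its
hypothesis, {\em model-4-CA} \cite[1.9]{DKM}, follows from 4-complete
amalgamation.

\begin{Fact}\label{dkm}
Suppose $T$ has model-4-CA, and $p\in S(A)$ is a non-trivial 1-based type of
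SU-rank 1. Then there are a model $M\supseteq A$, a group $G$ hyperdefinable
over $M$, and a generic $g\in G$ which is interbounded over $M$ with a
realization of $p$ outside $M$.
\end{Fact}

Indeed, the proof of \cite[5.1]{DKM} builds from such a $p$ a bounded
quadrangle of rank 1 elements, and \cite[4.3]{DKM} gives the group. By
\cite[2.3, 4.1]{DKM}, a generic of the group is interbounded, over an
independent parameter, with a conjugate of a vertex of the quadrangle.
Combining this with \ref{main}, \ref{stable}.2 and \ref{group}, we have the
following.

\begin{Theorem}
Let $T$ be simple and $n$-dependent, with model-4-CA. For each type $p$ of
SU-rank 1, one of the following holds.
\begin{enumerate}
\item $p$ is stable.
\item $p$ is trivial.
\item $p$ is 1-based, and is non-orthogonal to a generic type of a
hyperdefinable group of SU-rank 1 which has no smallest hyperdefinable subgroup
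of bounded index.
\end{enumerate}
\end{Theorem}

For definable Abelian groups, the condition in (3) produces linear forms over a
finite field. No higher amalgamation is needed here.

\begin{Corollary}
Let $T$ be supersimple and $n$-dependent. Let $G$ be a definable Abelian group
of SU-rank 1 having an unstable generic type. Then for some prime $\ell$, the
$\mathbb F_\ell$-vector space $V=\{x\in G\mid\ell x=0\}$ has finite index in
$G$ and carries an infinite uniformly definable family of linear forms
$V\to\mathbb F_\ell$.
\end{Corollary}

\begin{proof}
In a supersimple theory each $G^0_A$ is an intersection of definable subgroups
of finite index \cite[section 5.5]{W}. So by \ref{group}, $G$ has unboundedly
many definable subgroups of some finite index $m$. They all contain $mG$. Hence
$mG$ has infinite index, and since the rank is 1, it is finite. So $G$ has
finite exponent, and $V$ is infinite for some prime $\ell$. Thus $V$ has finite
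index.

It follows that $V$ too has unboundedly many definable subgroups of finite
index. Each is an intersection of kernels of definable linear forms. Therefore
there are unboundedly many such forms, and infinitely many of them are defined
by instances of one formula.
\end{proof}

\section{$\omega$-categorical theories}

We now deduce the extension of Zilber's theorem. Two known results are needed.

\begin{Fact}\label{known}
\begin{enumerate}
\item {\rm \cite{Z}, \cite{CHL}} An $\omega$-categorical theory of Morley rank
1 is 1-based.
\item {\rm \cite{W2}} A type analysable in 1-based types is 1-based. In
particular, if all types of SU-rank 1 in a supersimple theory are 1-based, then
so are all types of finite SU-rank.
\end{enumerate}
\end{Fact}

Infinite rank is excluded by the next lemma. Its plan, to look for a
pseudoplane of finite rank inside a type of rank $\omega$, comes from the
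stable case \cite{CHL}.

\begin{Lemma}\label{finite}
Let $T$ be $\omega$-categorical and supersimple. If all types of finite SU-rank
are 1-based, then all types have finite SU-rank.
\end{Lemma}

\begin{proof}
Otherwise there is a type of rank exactly $\omega$ over a finite set, which we
name. Let $P$ be its set of realizations. By the Lascar inequalities,
$$\cl(B)=\{x\in P\mid\SU(x/B)<\omega\}$$
is a pregeometry on $P$, and its independent sets are independent in the sense
of forking. Call a closed set of finite dimension a {\em flat}. By
$\omega$-categoricity flats are definable, and we identify each with its
canonical parameter. For the same reason the number
$$r_i=\max\{\SU(x/b)\mid b\text{ a tuple from $P$ of length}\leq i,\
x\in\cl(b)\}$$
exists and is finite for each $i\geq1$. We have:
\begin{quote}
$(*)$\ \ If a flat $X\in\acl(B)$ has dimension at most $i$ and $x\in X$, then
$\SU(x/B)\leq r_i$.
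\end{quote}
Indeed, $X$ has a basis $b$ with $b\ind_Bx$, and then
$\SU(x/B)=\SU(x/Bb)\leq r_i$.

The $r_i$ are unbounded. For the type has an extension of any given finite rank
$m$, and by supersimplicity some term of a Morley sequence in that extension
has rank $m$ over the earlier terms. So choose $j\geq2$ with $r_j>r_{j-1}$, and
take $x,b$ attaining $r_j$. Let $L=\cl(b)$. Then $\SU(x/L)\geq r_j$, and by
$(*)$, $L$ has dimension $j$.

Let $e=\cb(x/L)$, and let $c_1,\dots,c_j$ be $L$-independent realizations of
$\Lstp(x/L)$. By $(*)$ no $c_i$ is in the closure of the earlier ones, so they
form a basis of $L$. Thus $L\in\dcl(c_1\dots c_j)$. As
$c_1\dots c_j\ind_eL$, we get $L\in\bdd(e)$.

Put $C=c_1\dots c_{j-1}$ and $a=c_j$. Take $L'\equiv_CL$ with $L'\ind_CLa$.
From $a\ind C$ and $a\ind_LC$ we obtain
\begin{center}
$a\ind CL'$\quad and\quad $a\ind_LL'$.\ \ $(**)$
\end{center}
In particular $a\in L\setminus L'$. Since $C\subseteq L'$, the flat
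$X=\cl(L'\cup\{a\})$ equals $\cl(L\cup L')$. So
$X\in\dcl(L'a)\cap\dcl(LL')$.

By $(*)$, $\tp(a/L'X)$ has finite rank, hence is 1-based. By $(**)$,
$\cb(a/LL'X)=e$. Therefore $e\in\bdd(aL')$, and so $L\in\acl(aL')$. Now
$L\cap L'$ is a flat of dimension less than $j$ which contains $c_1$ and is
algebraic over $aL'$. By $(*)$, $\SU(c_1/aL')\leq r_{j-1}$. But by $(**)$,
$$\SU(c_1/aL')=\SU(c_1/L')=\SU(c_1/L)\geq r_j,$$
a contradiction.
\end{proof}

\begin{Theorem}\label{zilber}
Suppose that $T$ is $\omega$-categorical, supersimple and $n$-dependent for
some $n$. Then $T$ is 1-based, of finite SU-rank.
\end{Theorem}

\begin{proof}
By \ref{known}.2 and \ref{finite}, it suffices to show that each $p\in S(A)$ of
SU-rank 1 is 1-based. Extensions of 1-based types are 1-based, so by
supersimplicity we can assume $A$ is finite. By \ref{main} we can assume $p$ is
stable.

The solution set $D$ of $p$ is definable, and $\equiv^L_A$ is a definable
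equivalence relation on it with finitely many classes. By \ref{stable}.1 each
class is strongly minimal. Hence $D$, with all its $A$-definable relations, is
an $\omega$-categorical structure of Morley rank 1. This structure is 1-based
by \ref{known}.1. Independence of tuples in it agrees with independence over
$A$ in $T$, since both are computed by algebraic closure.

Let $a$ be a tuple from $D$ and $B\supseteq A$. Take a Morley sequence
$(a_i\mid i\leq\omega)$ in $\Lstp(a/B)$ with $a_0=a$, and put
$J=(a_i\mid i<\omega)$. In a 1-based stable structure an indiscernible sequence
is independent over its first term, so $a_\omega\ind_{Aa}J$. Also
$a_\omega\ind_{AJ}B$ by \ref{basic}.3. Hence $a_\omega\ind_{Aa}BJ$, and
$\cb(a/B)=\cb(a_\omega/BJ)\in\bdd(Aa)$.
\end{proof}

Hrushovski's examples in \cite{Hr} show that $n$-dependence cannot be omitted.
Read in the other direction, \ref{zilber} says that they, and all other
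$\omega$-categorical supersimple structures which are not 1-based, have
$\mathrm{IP}_n$ for every $n$. His $\omega$-categorical stable pseudoplane
shows that supersimplicity cannot be weakened to simplicity. Measurable
structures are supersimple \cite{EM}, so \ref{zilber} applies to the
$\omega$-categorical $n$-dependent ones. Finally, it applies to structures
which are only interpretable in a finitely homogeneous one.

\begin{Corollary}
A supersimple structure which is interpretable in a structure homogeneous in a
finite relational language has finite SU-rank, is 1-based, and has trivial
forking.
\end{Corollary}

\begin{proof}
Let $n\geq2$ bound the arities of the language. An atomic formula
$\varphi(x;y_1,\dots,y_n)$ omits one of its $n+1$ blocks of variables, so it
does not have $\mathrm{IP}_n$. The formulas without $\mathrm{IP}_n$ are closed
under Boolean combinations \cite{CPT}. By quantifier elimination the
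homogeneous structure is $n$-dependent. So the given structure is
$\omega$-categorical and $n$-dependent, and \ref{zilber} applies. If forking
were non-trivial, an infinite vector space would be interpretable
\cite[3.23]{DK}. But no infinite group is interpretable in a structure
homogeneous in a finite relational language \cite{Mac}.
\end{proof}

\end{document}
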